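\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On Asymptotic Stability of All Ground States\\
for the Discrete Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\em Every ground state of the discrete nonlinear Schr\"odinger equation on $\Z^d$, $d\ge3$,
with a cubic or higher power nonlinearity is shown to be asymptotically stable in $l^2$.
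No spectral hypothesis, genericity assumption or restriction on the charge is needed.
Consequently, every solution of almost minimal energy resolves into a free wave and at most one soliton.}
\end{abstract}

{\em Keywords}: discrete nonlinear Schr\"odinger equation, ground state, asymptotic stability,
internal modes, embedded eigenvalues, scattering.

{\em 2020 Mathematics Subject Classification}: 37K60, 37K40, 35Q55.

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{NLS}
\left\{\begin{array}{l}
i\dot\psi(x,t)=-\Delta\psi(x,t)-|\psi(x,t)|^{2p}\psi(x,t)\\[1mm]
\psi|_{t=0}=\psi_0
\end{array}\right|\quad x\in\Z^d,\quad t\in\R,
\end{equation}
where $d\ge3$ and $p\ge1$. The basic example is the cubic equation on $\Z^3$.
We put $n=2d$ and write the difference Laplacian as
$$
\Delta=A-n,\qquad Au(x)=\sum_{|y-x|=1}u(y).
$$
The norm and the scalar product of $l^2=l^2(\Z^d)$ are $\|\cdot\|$ and $\ip\cdot\cdot$.
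We also use the spaces $l^2_\si$ with the norms $\|u\|_\si=\|\langle x\rangle^\si u\|$,
where $\langle x\rangle=(1+|x|^2)^{1/2}$. We fix $\si=d+1$.

Problem \eqref{NLS} is globally well posed in $l^2$. It conserves the charge and the energy
$$
Q(\psi)=\|\psi\|^2,\qquad E(\psi)=D(\psi)-\frac1{p+1}\sum_x|\psi(x)|^{2p+2},
\qquad D(\psi):=\ip{-\Delta\psi}\psi .
$$
A {\em ground state} of charge $M>0$ is a minimizer for
$$
I(M)=\inf\{E(u):\ Q(u)=M\}.
$$
Weinstein \cite{W99} found a threshold $M_*>0$ such that there are no ground states for $M<M_*$,
while for $M>M_*$ they exist and $I(M)<0$. A ground state $\vp$ satisfies
\begin{equation}\label{stat}
(-\Delta+\om)\vp=|\vp|^{2p}\vp
\end{equation}
with some $\om>0$, so it gives the soliton $e^{i\om t}\vp$.
We shall see that $\vp=\vp_\om$ lies on a $C^1$ curve of solutions $\vp_\nu$ of \eqref{stat}
with frequencies $\nu$ close to $\om$.

We prove two theorems.

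\begin{theorem}\label{T1}
Let $d\ge3$, $p\ge1$, and let $\vp$ be any ground state. There exist $\delta_0,C>0$ such that
for $\delta:=\|\psi_0-\vp\|\le\delta_0$ the solution of \eqref{NLS} has the asymptotics
\begin{equation}\label{asym}
\psi(t)=e^{i\theta(t)}\vp_{\om_\pm}+e^{it\Delta}\Phi_\pm+r_\pm(t),\qquad
\|r_\pm(t)\|\to0,\quad t\to\pm\infty .
\end{equation}
Here $\theta$ is a real $C^1$ function, $\dot\theta(t)\to\om_\pm$, and
$|\om_\pm-\om|+\|\Phi_\pm\|\le C\delta$.
\end{theorem}

\begin{theorem}\label{T2}
Let $d\ge3$, $p\ge1$. For every $M>0$ there exists $\ve>0$ with the following property. If
$$
|Q(\psi_0)-M|<\ve,\qquad E(\psi_0)<I(M)+\ve,
$$
then \eqref{asym} holds either with the curve $\vp_\nu$ through some ground state of charge $M$,
or without the soliton term. The first case occurs for $M>M_*$, and the second for $M<M_*$.
\end{theorem}

The main step is Theorem \ref{spec}. It says that the linearization at any ground state has\\
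a) no nonzero eigenvalues outside the continuous spectrum, in particular no internal modes;\\
b) no eigenvalues or resonances at the edges of the continuous spectrum;\\
c) no eigenvalues or resonances inside it, the hyperbolic thresholds included.

We now describe earlier work. Weighted $t^{-3/2}$ decay for the linear equation on $\Z^3$ with a
generic potential was obtained by Kopylova \cite{K}, with nonlinear equations as the intended application.
Chen, Huang and Yao \cite{CHY} treated singular thresholds. The free $l^1\to l^\infty$ and Strichartz
estimates are due to Stefanov and Kevrekidis \cite{SK}. They give small data scattering for $p\ge3/d$,
which for $d=3$ is exactly our range.

The earlier asymptotic stability theorems for this equation that we know of are one-dimensional and
perturbative. Cuccagna and Tarulli \cite{CT}, Kevrekidis, Pelinovsky and Stefanov \cite{KPS},
and Mizumachi and Pelinovsky \cite{MP} considered small solitons created by an external potential,
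with high powers. The closest work is that of Maeda and Yoneda \cite{MY}, which followed Bambusi's
theorem on breathers \cite{B}. They proved \eqref{asym} for $d=1$, $p=3$ and sufficiently large $\om$,
and remarked that their large-frequency method can be applied in higher dimensions. Internal modes
in the same limit were studied by Pelinovsky and Sakovich \cite{PS}.
Minimization of the energy alone does not imply asymptotic stability on a lattice: Cuccagna \cite{C}
gave a counterexample with an external potential. Away from perturbative regimes, properties such as
a)--c) are usually taken as hypotheses.

We derive a)--c) from the variational problem. Inequalities for the lattice Green function show that
every minimizer is concentrated at one site, with explicit bounds valid down to $M=M_*$.
These bounds are strong enough for the spectral analysis. The only numerical input is the return
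probability of the three-dimensional random walk, and the remaining arithmetic can be checked by hand.

Several tools are borrowed. The modulation scheme goes back to Soffer and Weinstein \cite{SW} and
Buslaev and Perelman \cite{BP}, and the Lyapunov argument to Weinstein \cite{W86}. We handle the
time-dependent phase by an idea of Beceanu \cite{Be}. Division by the symbol on the complex Fermi
surface is the method of the lattice Rellich theorems of Shaban and Vainberg \cite{ShV} and
Isozaki and Morioka \cite{IM}.

The free operator is studied in \S\ref{S2} and the shape of ground states in \S\ref{S3}.
Properties a)--c) are established in \S\ref{S4}, and Theorem \ref{T1} in \S\ref{S5}.
Appendices A and B contain the proofs of two lemmas, and Appendix C that of Theorem \ref{T2}.

\section{Free resolvent}\label{S2}

The operator $-\Delta$ has the symbol $e(\xi)=n-2\sum_j\cos\xi_j$ and the spectrum $[0,2n]$.
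Put $R_0(z)=(-\Delta-z)^{-1}$.

\subsection{Dispersive estimates}

We use the theorem of Keel and Tao \cite{KT} in the following form. Suppose that $U(t)$ are uniformly
bounded in $l^2$ and $\|U(t)U(t')^*\|_{l^1\to l^\infty}\le C|t-t'|^{-\varrho}$. Then
$u\mapsto U(t)u$ is bounded from $l^2$ to $L^3_tl^6$ if $\varrho=1$, and to $L^2_tl^6$ if $\varrho=3/2$.

\begin{lemma}\label{free}
i) We have
\begin{equation}\label{decay}
\|e^{it\Delta}\|_{l^2_\si\to l^2_{-\si}}\le C\langle t\rangle^{-3/2}.
\end{equation}
ii) Let $i\dot u=-\Delta u+F_1+F_2$ on $[0,T)$, $T\le\infty$. Then, with $C$ independent of $T$,
$$
\|u\|_{L^\infty l^2}+\|u\|_{L^2l^2_{-\si}}+\|u\|_{L^3l^6}
\le C\big(\|u(0)\|+\|F_1\|_{L^2l^2_\si}+\|F_2\|_{L^1l^2}\big).
$$
If $T=\infty$ and the right side is finite, then $e^{-it\Delta}u(t)$ converges in $l^2$ as $t\to\infty$.
\end{lemma}

\begin{proof}
These facts are known (cf.\ \cite{K,SK}), and we recall the argument. The modulus of the kernel of
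$e^{it\Delta}$ is the product of Bessel functions $\prod_j|J_{x_j-y_j}(2t)|$. The van der Corput lemma gives
$|J_k(2t)|\le C\langle t\rangle^{-1/3}$ for all $k$, and $|J_k(2t)|\le C\langle t\rangle^{-1/2}$ for
$|k|\le|t|$. Hence the kernel is bounded both by $C\langle t\rangle^{-1}$ and by
$C\langle x-y\rangle^{3/2}\langle t\rangle^{-3/2}$.
The second bound gives \eqref{decay} in the Hilbert--Schmidt norm, since $2\si-3>d$.

For $F_1=F_2=0$, the $L^3l^6$ estimate follows from the Keel--Tao theorem, and the $L^2l^2_{-\si}$
estimate from \eqref{decay} by the $TT^*$ argument. Minkowski's inequality then handles $F_2$.
By duality,
$$
\Big\|\int e^{-it\Delta}F_1(t)\,dt\Big\|\le C\|F_1\|_{L^2l^2_\si}
$$
on any time interval. This gives the $L^\infty l^2$ bound and the convergence. It also gives the
$L^3l^6$ bound, by the Christ--Kiselev lemma \cite{CK}: the retarded part of an integral operator
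bounded from $L^2_t$ to $L^3_t$ is bounded. The $L^2l^2_{-\si}$ bound for the contribution of $F_1$
follows from \eqref{decay} and Young's inequality.
\end{proof}

By \eqref{decay}, $R_0(z):l^2_\si\to l^2_{-\si}$ extends norm-continuously to each closed half-plane
$\pm\Im z\ge0$. The boundary values are denoted $R_0(z\pm i0)$.

\subsection{Green function below the spectrum}

Let $X=\Z^d\setminus\{0\}$. Let $\pi_k$ be the probability that the simple random walk first returns to
its starting point at step $k$. For $0<s\le1$ put
$$
P(s)=\sum_k\pi_ks^k,\qquad \rho(s)=P(s)/s,\qquad \mu=n/s .
$$
Let $G_s(x-y)$ be the kernel of $(\mu-A)^{-1}=\mu^{-1}\sum_k(sA/n)^k$. It is finite also for $s=1$.
Let $h_s(x)$ be the expectation of $s^T1_{T<\infty}$, where $T\ge0$ is the first time at which
the walk started at $x$ visits $0$. Splitting paths at this time gives
\begin{equation}\label{Green}
G_s(x)=\frac{s\,h_s(x)}{n(1-P(s))},\qquad h_s(0)=1,\qquad 0<h_s\le\rho(s)\ \text{ on }X.
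\end{equation}
Indeed, $h_s=\rho(s)$ at the neighbours of $0$, and any path from $X$ to $0$ meets one of them.
On $X$ we have $Ah_s=\mu h_s$.

For $s<1$, the identities $\|G_s\|^2=-\partial_\mu G_s(0)$ and $(\mu-A)h_s=\mu(1-P)\delta_0$ yield
\begin{equation}\label{hid}
\sum_{X}h_s^2=sP'(s)-P(s),\qquad \ip{Ah_s}{h_s}=nP'(s).
\end{equation}
Here and below $\delta_0(x)$ is the Kronecker delta.

\begin{lemma}\label{walk}
Put $\bar P(s)=\frac16s^2+\frac1{24}s^4+\frac2{15}s^6$ and $\Lambda=2n-1$. For every $d\ge3$:\\
i) $P(s)\le\bar P(s)$ for $s\le1$, and $P'(s)\le\bar P'(s)$ for $s\le3/4$.\\
ii) If $s\le5/8$, then
$$
\mu\sum_Xh_s^2\le\frac n5,\qquad
\mu h_s(x)^2\le0.161\,(2.6\Lambda)^{1-|x|_\infty},\quad x\in X.
$$
\end{lemma}

The proof is given in Appendix A. In particular, $P(1)\le41/120$.

\begin{lemma}\label{hardy}
i) If $\|u\|=1$ and $y\in X$, then, with $w=|u(0)|^2+|u(y)|^2$,
\begin{equation}\label{cap}
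\frac{D(u)}n\ge0.658\,\|u\|_{l^\infty}^2,\qquad
\frac{D(u)}n\ge\frac45w-\frac15,\qquad \frac{D(u)}n\ge\frac23w-\frac19 .
\end{equation}
ii) Let $0\le U(x)<1$ and $\sum_x\frac{U(x)}{1-U(x)}\le1.92$. Then there is $c>0$ such that
$$
n\sum U|u|^2\le(1-c)D(u),\qquad u\in l^2.
$$
\end{lemma}

\begin{proof}
For a bounded $U\ge0$ and $s<1$ we have
\begin{equation}\label{BS}
\sum U|u|^2\le\|\sqrt U(\mu-A)^{-1}\sqrt U\|\,\big(D(u)+(\mu-n)\|u\|^2\big).
\end{equation}
i) Take for $U$ the indicator of one point and let $s\to1$. This gives the first inequality,
since $1-P(1)>0.658$. For the indicator of $\{0,y\}$, the operator norm in \eqref{BS} is at most
$(s+P)/(n(1-P))$ by \eqref{Green}. Hence
$$
\frac{D(u)}n\ge\frac{1-P(s)}{s+P(s)}\,w-\Big(\frac1s-1\Big).
$$
Take $s=5/6$ and $s=9/10$, where $\bar P<0.181$ and $\bar P<0.234$ respectively.

ii) By \eqref{Green}, $nG_s(x)\le nG_1(x)\le\delta_0(x)+41/79$. Since $1.92<79/41$, the function
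$U_1=U/(1-c)$ satisfies $U_1<1$ and $\sum U_1/(1-U_1)\le79/41$ for small $c>0$.
For $\zeta=\sqrt{U_1}/(1-U_1)$ we get
$$
\sum_y\sqrt{U_1(x)}\,nG_s(x-y)\sqrt{U_1(y)}\,\zeta(y)\le U_1(x)\zeta(x)+\sqrt{U_1(x)}=\zeta(x).
$$
By the Schur test, $n\|\sqrt{U_1}(\mu-A)^{-1}\sqrt{U_1}\|\le1$. Let $s\to1$ in \eqref{BS}.
\end{proof}

\section{Ground states}\label{S3}

If $\vp$ is a ground state, then so is $|\vp|$, because $D(|\vp|)\le D(\vp)$. By \eqref{stat}, a zero of
$|\vp|$ would spread to all its neighbours, so $|\vp|>0$. The equality $D(|\vp|)=D(\vp)$ then forces
the phase of $\vp$ to be constant. Using the symmetries of \eqref{NLS}, we assume from now on that
$\vp>0$ and $\vp(0)=\max\vp$. Put
$$
V=\vp^{2p},\qquad g=V(0),\qquad v=\max_XV.
$$

\begin{prop}\label{shape}
Every ground state satisfies
\begin{equation}\label{sh1}
\om\ge\tfrac23pn,\qquad \om<g<\om+n,\qquad g\ge n,\qquad pv\le0.06\,\om,
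\end{equation}
\begin{equation}\label{sh2}
(p+1)\sum_XV\le0.41\,n,\qquad (p+1)V(x)\le\tfrac13(2.6\Lambda)^{1-|x|_\infty},\quad x\in X.
\end{equation}
\end{prop}

\begin{proof}
Let $f=\vp/\sqrt M$, and put
$$
\tau=\frac{D(f)}n,\quad S=\sum f^{2p+2},\quad q=f(0)^2,\quad r=\max_Xf^2,\quad \kappa=\frac{M^p}{p+1}.
$$
{\bf Step i)}. We have $E(\vp)=M(n\tau-\kappa S)$, and \eqref{stat} gives $\om=(p+1)\kappa S-n\tau$.
Widely spread test functions show that $I(M)\le0$. Thus $n\tau\le\kappa S$, and
\begin{equation}\label{omlow}
\om\ge\frac p{p+1}M^pS\ge pn\tau>0.
\end{equation}
If $\kappa\le n$, then $\tau\le S$. If $\kappa>n$, comparison with $\sqrt M\delta_0$ gives
$n\tau\le n-\kappa(1-S)\le nS$. In both cases
\begin{equation}\label{tauup}
\tau\le S\le\sum f^4\le q^2+r(1-q).
\end{equation}
So the conclusion of Lemma \ref{hardy} ii) fails for $U=f^2$ and $u=f$. Therefore
\begin{equation}\label{qr}
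\frac q{1-q}+\frac{1-q}{1-r}\ge\sum\frac{f^2}{1-f^2}>1.92 .
\end{equation}
Since $r\le q<1$, this gives $q>0.47$.

{\bf Step ii)}. We exclude a second peak by showing that $2r\le\tau$. Suppose that $\tau<2r$.
Apply \eqref{cap} with $w=q+r$. Its third inequality, combined first with $\tau<2r$ and then with
\eqref{tauup}, gives
$$
6q-1<12r,\qquad 3r(3q-1)\le(3q-1)^2.
$$
Hence $6q-1<12q-4$, that is, $q>1/2$. In the same way, its second inequality gives
$$
4q-1<6r,\qquad r(5q-1)\le5q^2-4q+1.
$$
Hence $(4q-1)(5q-1)<6(5q^2-4q+1)$, that is, $(2q-1)(q-1)>0$. So $q<1/2$, a contradiction.

It follows that $v=M^pr^p\le M^pS/2\le\om$. We can thus define $s\in(0,1]$ by
$$
n/s=\mu:=n+\om-v .
$$
On $X$ we have $A\vp=(n+\om-V)\vp\ge\mu\vp$. This implies
\begin{equation}\label{comp}
\vp\le\vp(0)h_s,\qquad\text{and so}\qquad r\le\rho^2q,\quad\rho:=\rho(s)\le0.342 .
\end{equation}
Indeed, a positive supremum of $\vp-\vp(0)h_s$ would be attained in $X$. Since $\mu\ge n$, it would
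propagate from neighbour to neighbour up to the origin, where the difference is zero.

If $q\le0.595$, then $r\le0.07$ by \eqref{comp}. The left side of \eqref{qr} is then at most
$\frac{0.595}{0.405}+\frac{0.405}{0.93}<1.91$. Hence $q>0.595$.

{\bf Step iii)}. We now improve the bound on $s$. Since $(p+1)/2\le e^{(p-1)/2}$, we have
\begin{equation}\label{elem}
(p+1)z^{2p}\le2z^2,\qquad0\le z\le0.342 .
\end{equation}
Using \eqref{omlow}, \eqref{comp} and $S\ge q^{p+1}$, we obtain
\begin{equation}\label{vom}
\frac{pv}\om\le\frac{(p+1)r^p}{S}\le\frac{2\rho^2}q,\qquad
\frac1s-1=\frac{\om-v}n\ge\tau\Big(1-\frac{2\rho^2}q\Big).
\end{equation}
There are two lower bounds for $\tau$. First, $\tau\ge0.658q$ by \eqref{cap}. Second, for $s<1$,
\eqref{comp} and \eqref{hid} give $1-\tau=\ip{Af}f/n\le P'(s)$. Consequently
\begin{align}
1/s&\ge1+0.658\,(0.595-2\rho^2),\label{it1}\\
1/s&\ge1+(1-P'(s))(1-2\rho^2/0.595).\label{it2}
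\end{align}
In each row of the following table, a known bound on $s$ gives bounds on $\rho$ and $P'$ by
Lemma \ref{walk} i). These give a better bound on $s$.
\begin{center}
\begin{tabular}{c|c|c|c|c}
$s\le$&$\rho\le$&$P'(s)\le$&inequality used&new bound on $s$\\\hline
1&0.342&&\eqref{it1}&0.81\\
0.81&0.204&&\eqref{it1}&0.75\\
0.75&0.175&0.511&\eqref{it2}&0.70\\
0.70&0.154&0.425&\eqref{it2}&0.66\\
0.66&0.139&0.369&\eqref{it2}&0.63\\
0.63&0.129&0.332&\eqref{it2}&0.625
\end{tabular}
\end{center}
Thus $s\le5/8$, $\rho\le0.129$ and $\tau>2/3$.

{\bf Step iv)}. Now \eqref{omlow} gives $\om\ge\frac23pn$, and \eqref{vom} gives $pv\le0.06\om$.
Equation \eqref{stat} at the origin reads $g=n+\om-A\vp(0)/\vp(0)$, where $0<A\vp(0)/\vp(0)\le n\rho$.
This completes \eqref{sh1}.

Further, $g<\mu+v\le\mu+g\rho^2$, so $g\le1.02\mu$. By \eqref{comp} and \eqref{elem},
$$
(p+1)V\le2gh_s^2\le2.04\,\mu h_s^2\quad\text{on }X.
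$$
Lemma \ref{walk} ii) now gives \eqref{sh2}.
\end{proof}

\section{Linearized operator}\label{S4}

Put
$$
L_-=-\Delta+\om-V,\qquad L_+=L_--2pV.
$$
Both operators have the essential spectrum $[\om,\om+2n]$, and $L_\pm\le\om+2n$.
Since $L_-\vp=0$ and $\vp>0$, we have $L_-\ge0$, and $0$ is a simple isolated eigenvalue of $L_-$.
We write $L_-^{-1}$ for the inverse on $\vp^\perp$.

\subsection{Gap inequality}

Let $\dot h$ be the completion of real $l^2$ in the norm $D^{1/2}$. By \eqref{cap}, it is a space of
functions continuously embedded in $l^\infty$. Since $V\in l^1$, the quadratic form
$$
B(a,b)=D(a)-\sum Va^2+\ip{(L_-+\om)b}b-p\sum V(a+b)^2
$$
is continuous on real pairs $(a,b)\in\dot h\times l^2$.

\begin{lemma}\label{edge}
Let $\varkappa=pg/(pg-\om)>1$. There is $c>0$ such that
$$
B(a,b)\ge cD(a)\qquad\text{whenever}\quad b(0)=-\varkappa a(0).
$$
\end{lemma}

\begin{proof}
We drop the term $\ip{L_-b}b\ge0$ and eliminate $b$ site by site. On $X$, minimization in $b(x)$
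and \eqref{sh1} give
$$
\om b^2-pV(a+b)^2\ge-\frac{pV}{1-pV/\om}\,a^2\ge-\frac{pV}{0.94}\,a^2 .
$$
At the origin, the constraint gives $\om b^2-pg(a+b)^2=\om\varkappa a^2$. Moreover,
$$
g-\om\varkappa=g-\om-\frac{\om^2}{pg-\om}\le n-\frac{\om^2}{(p-1)\om+pn}\le\frac59n.
$$
Here we used $g<\om+n$, and the fact that the last fraction increases with $\om$ and is at least
$\frac49n$ at $\om=\frac23pn$. Therefore $B(a,b)\ge D(a)-n\sum Ua^2$, where
$$
U(0)=\frac59,\qquad U=\frac{(p+1)V}{0.94\,n}\quad\text{on }X.
$$
By \eqref{sh2} and $n\ge6$, we have $U\le0.06$ on $X$ and
$$
\sum\frac U{1-U}\le\frac54+\frac{0.41}{0.94^2}<1.72 .
$$
It remains to apply Lemma \ref{hardy} ii), which extends to $\dot h$ by density.
\end{proof}

\begin{cor}\label{gap}
i) For all $u\perp\vp$,
\begin{equation}\label{gapineq}
\ip{L_+u}u\ge\om^2\ip{L_-^{-1}u}u\ge\frac{\om^2}{\om+2n}\|u\|^2.
\end{equation}
ii) The operator $L_+$ is invertible. For $\nu$ near $\om$ there is a $C^1$ curve of real solutions
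$\vp_\nu\in l^2_{2\si}$ of \eqref{stat} with frequency $\nu$ and $\vp_\om=\vp$. Its derivative
$\vp'=\partial_\nu\vp_\nu|_{\nu=\om}$ satisfies
$$
L_+\vp'=-\vp,\qquad m:=\ip{\vp'}\vp\ne0.
$$
\end{cor}

\begin{proof}
i) We may take $u$ real. Put $w=\om L_-^{-1}u+\alpha\vp$, $a=u+w$, $b=u-w$. Since $\varkappa\neq1$,
we can choose $\alpha\in\R$ so that $b(0)=-\varkappa a(0)$. Then
$$
0\le\tfrac12B(a,b)=\ip{L_+u}u+\ip{L_-w}w-2\om\ip uw=\ip{L_+u}u-\om^2\ip{L_-^{-1}u}u .
$$
ii) We have $\ip{L_+\vp}\vp<0$. If $L_+u=0$ with $u\ne0$, then the form of $L_+$ is nonpositive on the
plane spanned by $u$ and $\vp$. This plane contains a nonzero vector orthogonal to $\vp$, contrary to
\eqref{gapineq}. Both in $l^2$ and in $l^2_{2\si}$, the operator $L_+$ is a compact perturbation of the
invertible operator $-\Delta+\om$. So it is invertible, and the implicit function theorem gives the curve.
Finally, $\ip{L_+\vp'}{\vp'}=-m$, so $m=0$ would contradict \eqref{gapineq} for $u=\vp'$.
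\end{proof}

\subsection{Absence of eigenvalues and resonances}

For a pair $a,b\in l^2_{-\si}$ put
$$
f_1=V\big((p+1)a+pb\big),\qquad f_2=V\big(pa+(p+1)b\big).
$$
These functions decay exponentially. The eigenfunctions and resonances of the linearized equation are
the solutions of
\begin{equation}\label{LS}
a=R_0(\lambda-\om+i0)f_1,\qquad b=R_0(-\lambda-\om-i0)f_2 .
\end{equation}

\begin{theorem}\label{spec}
Let $\Im\lambda\ge0$, $\lambda\ne0$. Then \eqref{LS} has only the zero solution in
$l^2_{-\si}\oplus l^2_{-\si}$.
\end{theorem}

The proof occupies the rest of this section. Any solution satisfies, pointwise,
\begin{equation}\label{sys}
(-\Delta+\om-\lambda)a=f_1,\qquad(-\Delta+\om+\lambda)b=f_2 .
\end{equation}
In terms of $u=a+b$ and $w=a-b$, this reads
\begin{equation}\label{sys2}
L_+u=\lambda w,\qquad L_-w=\lambda u .
\end{equation}

\subsubsection{Points outside the continuous spectrum}

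Let $\pm\lambda\notin[\om,\om+2n]$. Then $u,w\in l^2$. By \eqref{sys2}, $u\perp\vp$ and
$w-\lambda L_-^{-1}u$ is a multiple of $\vp$. Hence
$$
\ip{L_+u}u=\lambda^2\ip{L_-^{-1}u}u .
$$
If $u\ne0$, then \eqref{gapineq} and $L_\pm\le\om+2n$ give $\om^2\le\lambda^2\le(\om+2n)^2$, a
contradiction. So $u=0$, and then $w=0$.

For real $\lambda$, the map $(\lambda,a,b)\mapsto(-\lambda,\bar b,\bar a)$ preserves \eqref{LS}.
It therefore remains to consider $\lambda\in[\om,\om+2n]$. In this range $b\in l^1$.

\subsubsection{Edge points}

At the two edges the kernels in \eqref{LS} are real, so we may take $a$ and $b$ real.

Let $\lambda=\om$. Then $a=G_1*f_1\in\dot h$, and \eqref{sys} says that $(a,b)$ lies in the kernel of the
bilinear form of $B$. Also $B(\vp,-\vp)=0$. Hence
$$
B(a+\alpha\vp,\,b-\alpha\vp)=0\qquad\text{for all }\alpha\in\R.
$$
Choose $\alpha$ so that this pair satisfies the constraint of Lemma \ref{edge}. The lemma gives
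$a=-\alpha\vp$. The first equation in \eqref{sys} becomes $pV(a+b)=\alpha\om\vp$. Since $a+b$ is bounded
and $\vp/V=\vp^{1-2p}$ is not, we get $\alpha=0$. Thus $a=b=0$.

Let $\lambda=\om+2n$. Put $T=\lambda-L_-=n+A+V$, so that $0\le T\le\lambda$. Multiplication by
$(-1)^{x_1+\dots+x_d}$ conjugates $n+A$ to $-\Delta$. Hence $a$, $u$ and $w$ belong to the image of
$\dot h$ under this multiplication, and the bilinear form $T(\cdot,\cdot)$ is continuous and nonnegative
on that space. Equations \eqref{sys2} become
$$
(T+2pV)u=2\lambda b,\qquad Tw=-2\lambda b .
$$
Since $b\in l^1$, we may pair them with $u$ and $w$. Adding the results gives
$$
T(u,u)+2p\sum Vu^2+T(w,w)=4\lambda\|b\|^2 .
$$
On the other hand,
$$
2\lambda\|b\|^2=-T(w,b)\le T(w,w)^{1/2}\lambda^{1/2}\|b\|,
$$
so $T(w,w)\ge4\lambda\|b\|^2$. Therefore $\sum Vu^2=0$. Thus $u=0$, and $w=0$ by \eqref{sys2}.

\subsubsection{Interior points}

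Let $z=\lambda-\om\in(0,2n)$. Critical values of the symbol are allowed. We need the following lemma,
which is proved in Appendix B.

\begin{lemma}\label{div}
Let $0<z<2n$ and $|f(x)|\le Ce^{-\beta|x|_\infty}$ with $\beta>0$. Suppose that $\Im\ip{R_0(z+i0)f}f=0$.
Then for every $\beta'\in(0,\beta)$,
$$
|(R_0(z+i0)f)(x)|\le C'e^{-\beta'|x_1|}.
$$
\end{lemma}

The sum $\ip a{f_1}+\ip b{f_2}$ is real by the definition of $f_1$ and $f_2$. The term $\ip b{f_2}$ is real
because $R_0(-\lambda-\om)$ is self-adjoint. Hence $\Im\ip a{f_1}=0$. By \eqref{sh2}, the lemma applies
to $f_1$ with $e^\beta=2.5\Lambda$. So $a$ is bounded, and
\begin{equation}\label{fast}
a_k:=\sup_{x_1=k}|a(x)|\le C(2\Lambda)^{-|k|}.
\end{equation}
Put $a_*=\sup|a|$, $b_*=\sup_X|b|$ and $c_k=\sup_{x_1=k}|f_1(x)|$.

We solve the first equation in \eqref{sys}, $Aa=(n-z)a-f_1$, for $a$ at the neighbour of $x$ with the
smaller first coordinate. Since $|n-z|<n$, this gives
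$$
a_{k-1}\le(2n-2)a_k+a_{k+1}+c_k .
$$
Fix $j\ge0$, multiply by $\Lambda^{k-j-1}$, and sum over $k>j$. The series converge by \eqref{fast}
and \eqref{sh2}. Since $(2n-2)\Lambda^{-1}+\Lambda^{-2}\le1$, the terms $a_k$ with $k>j$ on the right are
absorbed by those on the left. Using \eqref{sh2}, we obtain
$$
a_j\le\sum_{k>j}\Lambda^{k-j-1}c_k\le\frac13\sum_{k\ge1}2.6^{1-k}(a_*+b_*).
$$
The same bound holds for $j\le0$ by reflection. Thus
\begin{equation}\label{ab}
a_*\le0.55\,(a_*+b_*).
\end{equation}
The first equation in \eqref{sys} at the origin gives $pg|b(0)|\le((p+1)g+2n)a_*$. Since $g\ge n$, we get
$|b(0)|\le4a_*$. The second equation in \eqref{sys} on $X$ gives
$$
(n+\om+\lambda)b_*\le|b(0)|+nb_*+\tfrac13(a_*+b_*).
$$
Here $\om+\lambda\ge2\om\ge8$, so $b_*\le\frac{13}{23}a_*$. Now \eqref{ab} yields $a_*\le0.87a_*$.
Hence $a=0$ and $b=0$. Theorem \ref{spec} is proved. \qed

\section{Long-time asymptotics}\label{S5}

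\subsection{Linearized equation}

On pairs $(a,b)$ we consider the operators ${\bf J}=\operatorname{diag}(1,-1)$,
$$
{\bf H}_0={\bf J}(-\Delta+\om),\qquad
{\bf V}=\begin{pmatrix}-(p+1)V&-pV\\ pV&(p+1)V\end{pmatrix},\qquad {\bf H}={\bf H}_0+{\bf V}.
$$
In the variables $u=a+b$, $w=a-b$ we have ${\bf H}(u,w)=(L_-w,L_+u)$. In the same variables, define
$$
\Pi(u,w)=m^{-1}\big(\ip u\vp\vp',\ \ip w{\vp'}\vp\big).
$$
This is a projection. The relations $L_-\vp=0$ and $L_+\vp'=-\vp$ give
$\Pi{\bf H}={\bf H}\Pi$ and ${\bf H}^2\Pi=0$ on $l^2_{-\si}$.

We add a damping term on the range of $\Pi$, and put ${\bf K}={\bf V}-i\Pi$. This operator is compact
from $l^2_{-\si}$ to $l^2_\si$.

\begin{prop}\label{lin}
There exist $\ve_0,C>0$ with the following property. Let $\gamma$ be a continuous real function on $[0,T]$
with $|\gamma|\le\ve_0$, and let $Z\in C^1([0,T],l^2\oplus l^2)$ solve
\begin{equation}\label{Zeq}
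i\dot Z=({\bf H}_0+\gamma(t){\bf J}+{\bf K})Z+{\bf F}_1+{\bf F}_2 .
\end{equation}
Then
$$
\|Z\|_{L^2l^2_{-\si}}+\|Z\|_{L^3l^6}\le
C\big(\|Z(0)\|+\|{\bf F}_1\|_{L^2l^2_\si}+\|{\bf F}_2\|_{L^1l^2}\big).
$$
\end{prop}

\begin{proof}
Put
$$
U_\gamma(t,t')=e^{-i{\bf J}\int_{t'}^t\gamma}\,e^{-i(t-t'){\bf H}_0},\qquad
{\cal T}_\gamma{\bf F}(t)=i\int_0^tU_\gamma(t,t'){\bf F}(t')\,dt'.
$$
The Duhamel formula reads
\begin{equation}\label{Duh}
(1+{\cal T}_\gamma{\bf K})Z=U_\gamma(t,0)Z(0)-{\cal T}_\gamma({\bf F}_1+{\bf F}_2).
\end{equation}
Scalar phases do not change the norms in Lemma \ref{free} ii), so its estimates hold for $U_\gamma$
uniformly in $\gamma$. It suffices to invert $1+{\cal T}_\gamma{\bf K}$ in $L^2(0,T;l^2_{-\si})$ with a
bound independent of $T$ and $\gamma$. The $L^3l^6$ estimate then follows from \eqref{Duh}.

{\bf Step i)}. Let $\gamma=0$. The Fourier--Laplace transform turns $1+{\cal T}_0{\bf K}$ into
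multiplication by $1+{\bf R}_0(\lambda){\bf K}$, where
$$
{\bf R}_0(\lambda)=\operatorname{diag}\big(R_0(\lambda-\om+i0),\,-R_0(-\lambda-\om-i0)\big),\qquad\Im\lambda\ge0 .
$$
The operator ${\bf R}_0(\lambda){\bf K}$ is compact in $l^2_{-\si}$. It is analytic for $\Im\lambda>0$,
norm-continuous for $\Im\lambda\ge0$, and tends to zero at infinity.

Suppose that $\Psi+{\bf R}_0(\lambda){\bf K}\Psi=0$. Then $({\bf H}-i\Pi-\lambda)\Psi=0$. Applying $\Pi$,
we get $({\bf H}-i-\lambda)\Pi\Psi=0$. Since ${\bf H}^2\Pi=0$ and $\lambda\neq-i$, it follows that
$\Pi\Psi=0$. Thus $\Psi$ solves \eqref{LS}. If $\lambda\ne0$, then $\Psi=0$ by Theorem \ref{spec}.
If $\lambda=0$, then $\Psi\in l^2$ and $L_+u=L_-w=0$. So $u=0$ and $w$ is a multiple of $\vp$, whence
$\Psi=\Pi\Psi=0$.

By the Fredholm alternative, $(1+{\bf R}_0(\lambda){\bf K})^{-1}$ exists and is bounded uniformly in
$\Im\lambda\ge0$. By the Paley--Wiener theorem, $1+{\cal T}_0{\bf K}$ has a bounded causal inverse in
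$L^2(0,\infty;l^2_{-\si})$. Causality gives the same bound on every interval $(0,T)$.

{\bf Step ii)}. By \eqref{decay} and Young's inequality,
$$
\|{\cal T}_\gamma-{\cal T}_0\|_{L^2l^2_\si\to L^2l^2_{-\si}}\le
C\int_0^\infty\min(1,\ve_0t)\langle t\rangle^{-3/2}dt\le C\sqrt{\ve_0}.
$$
For small $\ve_0$, a Neumann series completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Since $\overline{\psi(-t)}$ also solves \eqref{NLS}, we consider only $t\to+\infty$.

{\bf Step i)}. Since $m\ne0$, the implicit function theorem gives $C^1$ functions $\theta(t)$, $\nu(t)$ with
\begin{equation}\label{mod}
\psi=e^{i\theta}(\vp_\nu+\eta),\qquad\ip{\Re\eta}\vp=\ip{\Im\eta}{\vp'}=0,
\end{equation}
as long as $|\nu-\om|+\|\eta\|$ stays small. At $t=0$ this quantity is $O(\delta)$.

Conservation of charge gives
$$
Q(\vp)+O(\delta)=Q(\vp_\nu)+2\ip{\vp_\nu-\vp}{\Re\eta}+\|\eta\|^2.
$$
As $\partial_\nu Q(\vp_\nu)=2m\neq0$ at $\nu=\om$, we get $|\nu-\om|\le C(\delta+\|\eta\|^2)$.

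The functional $E+\om Q$ is conserved, and its increment from $\vp$ to $\vp+\zeta$ equals
$$
\ip{L_+\Re\zeta}{\Re\zeta}+\ip{L_-\Im\zeta}{\Im\zeta}+O(\|\zeta\|^3).
$$
The operator $L_+$ is coercive on $\vp^\perp$ by \eqref{gapineq}. The operator $L_-$ is coercive on
$(\vp')^\perp$ because $m\ne0$. Taking $\zeta=\vp_\nu-\vp+\eta$, we find
$\|\eta\|^2\le C(\delta^2+|\nu-\om|^2+\|\eta\|^3)$. By continuity, for small $\delta$ the decomposition
\eqref{mod} holds for all $t$, and
\begin{equation}\label{orb}
|\nu(t)-\om|+\|\eta(t)\|\le C\delta .
\end{equation}

{\bf Step ii)}. Put $N(z)=|z|^{2p}z$ and $\gamma=\dot\theta-\om$. Substitution of \eqref{mod} into
\eqref{NLS} gives
\begin{equation}\label{eta}
i\dot\eta=(-\Delta+\om+\gamma)\eta-(p+1)V\eta-pV\bar\eta+F_1+F_2,
\end{equation}
where
\begin{gather*}
F_1=(\dot\theta-\nu)\vp_\nu-i\dot\nu\,\partial_\nu\vp_\nu-{\cal R},\qquad F_2=-N(\eta),\\
{\cal R}=N(\vp_\nu+\eta)-N(\vp_\nu)-N'(\vp)\eta-N(\eta).
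\end{gather*}
Here $N'$ is the real derivative. Since $p\ge1$, the second derivative of $N$ is locally Lipschitz.
Comparing the Taylor formulas for $N$ at $\vp_\nu$ and at $0$, we get
$$
|{\cal R}|\le C\big(|\vp_\nu-\vp|+|\vp_\nu||\eta|\big)|\eta|.
$$
Since $\vp_\nu$ is a $C^1$ curve in $l^2_{2\si}$, this and \eqref{orb} give
$\|{\cal R}\|_\si\le C\delta\|\eta\|_{-\si}$.

Pair the imaginary part of \eqref{eta} with $\vp$, and the real part with $\vp'$. The terms with
$\dot\eta$ and with $L_\pm$ vanish, by \eqref{mod} and the relations $L_-\vp=0$, $L_+\vp'=-\vp$.
The coefficients of $\dot\nu$ and of $\dot\theta-\nu$ in the two identities are $-m+o(1)$ and $m+o(1)$
as $\delta\to0$. Writing $\gamma=(\dot\theta-\nu)+(\nu-\om)$, we conclude that
\begin{equation}\label{par}
|\dot\nu|+|\dot\theta-\nu|\le C\delta\|\eta\|_{-\si}.
\end{equation}
Therefore
$$
|\gamma|\le C\delta,\qquad\|F_1\|_\si\le C\delta\|\eta\|_{-\si},\qquad\|F_2\|\le\|\eta\|_{l^6}^3 .
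$$

{\bf Step iii)}. The pair $Z=(\eta,\bar\eta)$ satisfies $\Pi Z=0$ by \eqref{mod}. So it solves \eqref{Zeq}
with ${\bf F}_j=(F_j,-\bar F_j)$. Let $y(T)$ be the sum of the norms of $\eta$ in $L^2(0,T;l^2_{-\si})$
and $L^3(0,T;l^6)$. Proposition \ref{lin} gives
$$
y(T)\le C\big(\delta+\delta\,y(T)+y(T)^3\big).
$$
Since $y$ is continuous and $y(0)=0$, we have $y(\infty)\le C\delta$ for small $\delta$.

The function $\zeta=e^{i\theta}\eta$ satisfies
$$
i\dot\zeta=-\Delta\zeta+e^{i\theta}\big(F_1-(p+1)V\eta-pV\bar\eta\big)+e^{i\theta}F_2 .
$$
By Lemma \ref{free} ii), there is $\Phi_+\in l^2$ with $\|\zeta(t)-e^{it\Delta}\Phi_+\|\to0$.
By \eqref{orb}, $\|\Phi_+\|\le C\delta$.

In particular, $\|\eta(t)\|\to\|\Phi_+\|$ and $\|\eta(t)\|_{-\si}\to0$. Conservation of charge now shows that
$$
Q(\vp_{\nu(t)})\to Q(\psi_0)-\|\Phi_+\|^2.
$$
The function $Q(\vp_\nu)$ is strictly monotone near $\om$, so $\nu(t)$ has a limit $\om_+$.
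By \eqref{orb} and \eqref{par}, $|\om_+-\om|\le C\delta$ and $\dot\theta\to\om_+$.
This proves \eqref{asym}. \qed

\section{Appendix A}

Here we prove Lemma \ref{walk}. For $d=3$, Watson's integral \cite{Wa} gives the classical value
$P(1)=0.3405\ldots$ In every dimension,
$$
\frac1{1-P(1)}=nG_1(0)=\int_0^\infty e^{-t}\Big(\frac1{2\pi}\int_0^{2\pi}e^{(t/d)\cos\xi}d\xi\Big)^d dt,
$$
and this decreases with $d$ by H\"older's inequality. Hence, for $d\ge3$,
$$
P(1)<\frac{41}{120}=\frac16+\frac1{24}+\frac2{15}.
$$
There are $n$ closed paths of length two from the origin and $3n^2-3n$ of length four. So
$$
\pi_2=\frac1n\le\frac16,\qquad\pi_4=\frac{2n-3}{n^3}\le\frac1{24},
$$
and $\pi_k=0$ for odd $k$. Suppose that $c_2,c_4\ge c_6\ge c_k\ge0$ for all even $k\ge8$. Then
$$
\sum c_k\pi_k\le(c_2-c_6)\pi_2+(c_4-c_6)\pi_4+c_6P(1)\le\frac{c_2}6+\frac{c_4}{24}+\frac{2c_6}{15}.
$$
This applies to $c_k=s^k$ for $s\le1$, and to $c_k=ks^{k-1}$ for $s\le3/4$, which proves i).
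It also applies to $c_k=(k-1)s^k$ for $s\le5/8$. Then \eqref{hid} gives
$$
\mu\sum_Xh_s^2\le n\Big(\frac s6+\frac{s^3}8+\frac{2s^5}3\Big)\le\frac n5 .
$$

It remains to prove the pointwise bound. Now $\mu\ge1.6n\ge9.6$. Let $\rho=\rho(s)$, and let
$\rho_2\le\rho$ be the supremum of $h_s$ over $|x|_1\ge2$. Such a point is adjacent to at most two
neighbours of the origin. So the equation $Ah_s=\mu h_s$ on $X$ gives
$$
\mu\rho\le1+(n-1)\rho_2,\qquad\mu\rho_2\le2\rho+(n-2)\rho_2 .
$$
For $n\ge6$ we have $2(n-1)\le0.19\cdot1.6n(0.6n+2)\le0.19\mu(\mu-n+2)$. Hence
$\mu\rho\le1+0.19\mu\rho$, and
$$
\mu\rho^2\le1.24^2/9.6<0.161 .
$$
A walk going to the origin from a point with $x_j=k\ge1$ must first reach the hyperplane $x_j=1$,
where $h_s\le\rho$. The generating function $\vartheta<1$ of the time needed to decrease $x_j$ by one
satisfies
$$
\vartheta=\frac sn\big(1+(n-2)\vartheta+\vartheta^2\big),\qquad\text{that is,}\qquad
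\vartheta+\frac1\vartheta=\mu-n+2\ge0.6n+2 .
$$
By the strong Markov property and symmetry, $h_s(x)\le\rho\,\vartheta^{|x|_\infty-1}$ on $X$.
Finally, $\vartheta<0.2$, so $\vartheta^{-2}\ge(0.6n+1.8)^2\ge2.6\Lambda$ for $n\ge6$. \qed

\section{Appendix B}

Here we prove Lemma \ref{div}. Choose $\beta_1\in(\beta',\beta)$ and $\beta_2,\dots,\beta_d>0$ with
$\sum\beta_j<\beta$. The Fourier transform $\hat f$ is periodic and analytic in the domain
$\Omega=\{|\Im\xi_j|<\beta_j,\ j=1,\dots,d\}$. The hypothesis says that
$$
\int_{[-\pi,\pi]^d}\frac{\ve|\hat f(\xi)|^2}{(e(\xi)-z)^2+\ve^2}\,d\xi\to0,\qquad\ve\to+0 .
$$
Hence $\hat f$ vanishes at every real point where $e(\xi)=z$ and $\nabla e(\xi)\ne0$.

Split $\hat f$ into parts which are even or odd in each variable:
$$
\hat f(\xi)=\sum_{J\subset\{1,\dots,d\}}f_J(\cos\xi_1,\dots,\cos\xi_d)\prod_{j\in J}\sin\xi_j .
$$
The functions $f_J$ are analytic in the product ${\cal E}$ of the open filled ellipses
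$\{\cos\xi_j:|\Im\xi_j|<\beta_j\}$. Consider the complex hyperplane
$$
\Gamma=\Big\{c:\ n-2\sum c_j=z\Big\}.
$$
Since $0<z<2n$, it meets the open real cube $(-1,1)^d$. The points of this intersection correspond to
real $\xi$ with $\nabla e(\xi)\ne0$, and $e$ is even in each variable. So each $f_J$ vanishes on
$\Gamma\cap(-1,1)^d$.

The set $\Gamma\cap{\cal E}$ is convex, hence connected. By the uniqueness theorem, $f_J=0$ on all of it.
Thus $f_J(c)/(n-2\sum c_j-z)$ is analytic in ${\cal E}$, and $\hat f/(e-z)$ is analytic in $\Omega$.
By dominated convergence, this quotient is the Fourier transform of $R_0(z+i0)f$.
Shifting the contour to $\Im\xi_1=\pm\beta'$ gives the required bound. \qed

\section{Appendix C. Asymptotic completeness at low energies}

Here we prove Theorem \ref{T2}. Take any sequence $u_j$ with $Q(u_j)\to M$ and
$\limsup E(u_j)\le I(M)$. Arguing by contradiction, it suffices to prove the conclusion for
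$\psi_0=u_j$ along a subsequence. There are two cases.

i) Suppose that $\|u_j\|_{l^\infty}\not\to0$. After translations, a subsequence converges weakly to some
$\vp\ne0$. Write $Q(\vp)=\alpha M$ with $0<\alpha\le1$. By the Brezis--Lieb lemma,
$$
E(u_j)=E(\vp)+E(u_j-\vp)+o(1),\qquad Q(u_j-\vp)\to(1-\alpha)M .
$$
If $Q(w)=\alpha'M$ with $0<\alpha'<1$, then $E(w)>\alpha'E(w/\sqrt{\alpha'})\ge\alpha'I(M)$.
So $\alpha<1$ would give $\liminf E(u_j)>I(M)$. Hence $\alpha=1$, the convergence is strong, and $\vp$ is
a ground state. Theorem \ref{T1} applies for large $j$. This case is impossible for $M<M_*$.

ii) Suppose that $\|u_j\|_{l^\infty}\to0$. Then $\limsup D(u_j)\le I(M)\le0$. This is impossible for
$M>M_*$, and otherwise it gives $D(u_j)\to0$. We claim that
\begin{equation}\label{small}
\|e^{it\Delta}u_j\|_{L^3(\R;l^6)}\to0 .
\end{equation}
Let $\chi$ be the Fourier multiplier with symbol $\prod_k\chi_1(\xi_k)$, where
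$\chi_1\in C_0^\infty(-1,1)$, $0\le\chi_1\le1$, and $\chi_1=1$ near $0$. Then
$\|(1-\chi)u_j\|^2\le CD(u_j)\to0$, and Lemma \ref{free} handles this part of $u_j$.

On the support of $\chi_1$ the second derivative of $\cos\xi$ does not vanish. Hence
$\|\chi^2e^{it\Delta}\|_{l^1\to l^\infty}\le C\langle t\rangle^{-3/2}$. By the Keel--Tao theorem, the functions
$w_j=\chi e^{it\Delta}u_j$ are bounded in $L^2l^6$. By \eqref{cap},
$$
\|w_j(t)\|_{l^6}^3\le\|w_j(t)\|_{l^\infty}^2\|w_j(t)\|\le CD(u_j)\to0
$$
uniformly in $t$. So $w_j\to0$ in $L^3l^6$, and \eqref{small} follows.

The solution $\psi$ with $\psi_0=u_j$ satisfies $\|N(\psi)\|\le C(M)\|\psi\|^3_{l^6}$. By Lemma \ref{free},
$$
\|\psi\|_{L^3(0,T;l^6)}\le\|e^{it\Delta}u_j\|_{L^3(\R;l^6)}+C\|\psi\|^3_{L^3(0,T;l^6)} .
$$
For large $j$, \eqref{small} and continuity in $T$ give $\psi\in L^3(0,\infty;l^6)$. Then
$N(\psi)\in L^1l^2$, and $e^{-it\Delta}\psi(t)$ converges in $l^2$ as $t\to+\infty$. Negative times are
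treated in the same way. \qed

\end{document}
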